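\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\EX}{\mathbf{E}}
\newcommand{\PP}{\mathbf{Pr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Occ}{\mathrm{Occ}}
\newcommand{\err}{\mathrm{err}}

\begin{document}

\title{Fully dynamic $(2-\eps)$-approximate matching\\ in $n^{\eps^{3/2-o(1)}}$ update time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that maintains an explicit matching in a general graph on $n$ vertices under edge insertions and deletions. For every large constant $k$, it takes amortized $O(n^{1/k}\log n)$ time per update, and its matching has at least $\frac12+k^{-2/3-o(1)}$ times the maximum size. Equivalently, a $(2-\eps)$-approximation can be maintained in amortized time $n^{\eps^{3/2-o(1)}}$. The hierarchical algorithm of Behnezhad and Khanna, with essentially the same update time, is proved to exceed $\frac12$ by an amount that is doubly exponentially small in $k$.
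\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph on $n$ vertices, and let $\mu(G)$ be the size of a maximum matching in it. A matching is \emph{$c$-approximate} if it has at least $\mu(G)/c$ edges. In the fully dynamic setting, $G$ starts with no edges and changes by one insertion or deletion at a time. The algorithm must hold a large matching after every update.

Baswana, Gupta and Sen \cite{BGS} maintain a maximal matching, which is $2$-approximate, in expected amortized $O(\log n)$ time. Solomon \cite{Sol} reduced this to $O(1)$. Both algorithms are randomized. For deterministic maximal matching, Chuzhoy, Khanna and Song \cite{CKS} recently obtained $n^{1/2+o(1)}$ time. The paper \cite{BGS} closes by asking what a factor below $2$ costs, and this has become a central question of the area.

Gupta and Peng \cite{GP} obtain factor $1+\eps$ in $O_\eps(n)$ time, and Bernstein and Stein \cite{BS} obtain factor $3/2+\eps$ in $O_\eps(\sqrt n)$ time. Factor $1+\eps$ has since been achieved in slightly sublinear time \cite{Liu}, and in time governed by the density of ordered Ruzsa--Szemer\'edi graphs \cite{BG,AKK}. If only the \emph{size} of the matching is wanted, polylogarithmic time suffices to beat $2$ \cite{Beh,BKSW,ABR}. No such result is known for the matching itself.

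What is known is that $2$ can be beaten with any polynomial update time, however small its exponent \cite{BHN,BLM,Wajc,BK}. The difficulty is the size of the gain. The work closest to ours is that of Behnezhad and Khanna \cite{BK}. Their algorithm is randomized, assumes an oblivious adversary, and takes worst-case time $\tilde O(n^{1/k})$. They prove that it keeps a fraction $\frac12+2^{-2^{O(k)}}$ of the optimum. For factor $2-\eps$ this gives update time $n^{O(1/\log\log(1/\eps))}$. We show that the gain can be made polynomial in $1/k$, and in fact much larger than $1/k$.

\begin{theorem}\label{thm:main}
For every $\gamma>0$ and every sufficiently large integer $k$, there is a deterministic fully dynamic algorithm for general graphs that explicitly maintains a matching of size at least
\[
\Bigl(\tfrac12+k^{-2/3-\gamma}\Bigr)\mu(G).
\]
It takes $O_k(n\log n)$ time to initialize and amortized $O_k(n^{1/k}\log n)$ time per update.
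\end{theorem}

Taking $k=\lfloor \eps^{-1/(2/3+\gamma)}\rfloor$ for a small enough $\gamma$ gives the following.

\begin{corollary}
For every $\beta<3/2$ and every sufficiently small $\eps>0$, a $(2-\eps)$-approximate matching can be maintained deterministically in amortized $O_\eps(n^{\eps^{\beta}})$ time per update.
\end{corollary}

This does not settle whether a fixed factor below $2$ is possible in polylogarithmic time. The constants hidden in $O_k$ are also very large, since they are towers of exponentials.

\section{An overview}

The algorithm passes the graph through $k$ \emph{stages}. Each stage discards all but about an $n^{-1/k}$ fraction of its edges, and is rebuilt $n^{1/k}$ times as often as the stage before it. The last stage is small enough for its matching to be recomputed lazily, as in \cite{GP}. Rebuilding at geometrically spaced time scales is familiar from \cite{BK,AKK}. What is new is the rule for choosing the edges to keep, and its analysis.

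Suppose that the last stage has only a small matching. Then it has, roughly, a small fractional vertex cover $c$. We arrange for each stage to attach to each vertex a \emph{forecast} of its future. The last stage but one forecasts the value of $c$, the stage before it forecasts that forecast, and so on. An edge is discarded only if the forecasts at its ends say that it will be covered. The edges that are kept force the forecasts to be accurate.

Let $X_p$ be the average of $c$ over the vertices with the same first $p$ forecasts. Then $X_1,\dots,X_k$ is a martingale. If an edge $uv$ of a maximum matching is discarded at stage $p$, then $X_p(u)+X_p(v)\ge1$, up to small errors. One of its ends therefore reaches $\frac12$, and Doob's inequality shows that $c$ has total weight at least $\mu(G)/2$. This is the familiar factor $2$.

Now suppose that $c$ has weight at most $(\frac12+x^2)\mu(G)$. Doob's inequality is then almost tight, and this has two consequences in a window of width about $x$ around $\frac12$.
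\begin{enumerate}
\item The martingale sets new records in steps of size $O(x^2)$.
\item On average it crosses the window within $O(kx)$ stages.
\end{enumerate}
Hence $1/x=O(kx)$, which is already a gain of order $1/k$.

Our forecasts give more, because they describe the whole future of a vertex. The future of $u$ turns out to be distributed like the \emph{mirror image} of the future of $v$. A martingale that climbs in small steps, and whose reflection behaves in the same way, must wander like a random walk. It needs nearly $1/x^2$ steps to cross the window, rather than $1/x$. This gives $k\ge x^{-3+o(1)}$, and so a gain of $x^2=k^{-2/3-o(1)}$.

Several ingredients come from earlier work. Keeping the edges whose ends carry too little weight is the idea behind the edge-degree constrained subgraph of \cite{BS}. Accuracy of the forecasts is a form of calibration \cite{FV}. We obtain it from the minimax theorem, as in Hart's argument \cite{Hart}, together with the potential function of online gradient descent \cite{Zin}. Random walks were used in the opposite direction by Assadi, Jiang and Xiang \cite{AJX1,AJX2}, to show that single-pass semi-streaming algorithms cannot beat factor $2$. Martingales that are invariant under reflections were studied, in an exact setting, by Dubins, \'Emery and Yor \cite{DEY}.

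\subsection{Organization of the paper}

Section~\ref{sec:prelim} defines \emph{mirror systems}, the probabilistic objects described above. Section~\ref{sec:alg} presents the algorithm and shows that its ratio is, up to an arbitrarily small error, at least the least cost of a mirror system. Section~\ref{sec:cost} bounds this cost, first by a simple argument that gains $\Omega(1/k)$ and then by the full argument. Two elementary lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

We write $z^+=\max(z,0)$, and we identify a graph with its set of edges. Throughout, $\theta\le\frac12$ is the reciprocal of an integer. A matching of size at least $(1-\theta)\mu(H)$ in a graph $H$ can be found deterministically in $O(|H|/\theta)$ time \cite{MV}.

The next lemma lets us treat general graphs much as if they were bipartite. It is proved in the Appendix.

\begin{lemma}\label{lem:cover}
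Let $H$ be a graph and let $M^*$ be a matching in $H$. There is a function $c:V\to\{0,\frac12,1\}$ with $\sum_v c(v)\le(1+\theta)\mu(H)$ such that $c(u)+c(v)\ge1$ holds for every edge $uv$ of $M^*$, and fails for at most $\mu(H)/\theta$ edges of $H$.
\end{lemma}

\subsubsection*{Mirror systems}

Let $\Xi$ be a finite set of points with positive weights. We write $m(E)$ for the weight of a subset $E$, and $\int_E$ for a weighted sum over $E$. The total weight need not be $1$. Let $\cF_1,\dots,\cF_k$ be partitions of $\Xi$ into \emph{cells}, each refining the one before it. Conditional expectations, martingales and stopping times refer to this filtration. A random point of a cell is drawn with probability proportional to its weight. We use the optional stopping theorem and Doob's maximal inequality freely.

\begin{definition}\label{def:mirror}
A \emph{$k$-step mirror system} consists of such a filtered set together with
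\begin{itemize}
\item a nonnegative martingale $X_1,\dots,X_k$;
\item a set of \emph{marked} points of total weight $2$, with a weight-preserving involution $\iota$ on it;
\item a time $\tau(\xi)\in\{1,\dots,k\}$ for each marked point $\xi$, with $\tau(\iota\xi)=\tau(\xi)$. It need not be a stopping time.
\end{itemize}
For every marked $\xi$ we require the following, where $p=\tau(\xi)$ and $P,P'$ are the cells of $\cF_p$ that contain $\xi$ and its \emph{partner} $\iota\xi$.
\begin{enumerate}
\item[(M1)] $X_p(P)+X_p(P')\ge1$.
\item[(M2)] A random point $\zeta$ of $P$ and a random point $\zeta'$ of $P'$ can be coupled so that, for all $\rho>0$,
\[
\PP\Bigl[\max_{t\ge p}|X_t(\zeta)+X_t(\zeta')-1|>\rho\Bigr]\le\frac{X_p(P)+X_p(P')-1+1/k}{\rho}.
\]
\end{enumerate}
The \emph{cost} of the system is $\int_\Xi X_k$. We write $\alpha_k$ for the infimum of the costs of $k$-step mirror systems.
\end{definition}

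By (M1), the points at which the martingale reaches $\frac12$ have weight at least $1$. Doob's inequality then gives $\alpha_k\ge\frac12$. The constant martingale $\frac12$ shows that $\alpha_k\le1$.

\section{Fully dynamic algorithm with amortized $O(n^{1/k}\log n)$ time per update}\label{sec:alg}

Fix an integer $k\ge2$ and a real $\eta>0$. Choose $\theta$ so that $10k^2\sqrt\theta\le\min(\eta,\frac13)$. In this section a \emph{constant} may depend on $k$ and $\theta$, and on nothing else.

\subsection{Types and a basic subroutine used by the algorithm}

For $p=k,k-1,\dots,1$ we define a finite set $\Omega_p$ of \emph{types}. It has a \emph{null} type $0$ and a symmetric relation $\sim$ called \emph{compatibility}.

Let $\Omega_k=\{0,\frac12,1\}$, with $t\sim t'$ if $t+t'\ge1$. For $p<k$, let $\cA_p$ be the family of all subsets of $\Omega_{p+1}\setminus\{0\}$, and put $d_p=|\cA_p|$. A pair $(A,B)\in\cA_p^2$ is \emph{blocking} if, whenever $t\sim t'$ in $\Omega_{p+1}$, we have $t\in A$ or $t'\in B$. Now let $\Omega_p$ be the set of all functions
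\[
t:\cA_p\to\{0,\theta,2\theta,\dots,1\}.
\]
The null type is the zero function, and
\[
t\sim t'\quad\Longleftrightarrow\quad t(A)+t'(B)\ge1-2\theta\ \text{ for every blocking pair }(A,B).
\]
One should read $t(A)$ as a lower estimate of the probability that the next type of the vertex lies in $A$. In every $\Omega_p$, a type that is compatible with $0$ is compatible with all types.

Blocking pairs are useful because of the following form of Strassen's theorem, proved in the Appendix.

\begin{lemma}\label{lem:couple}
Let $\lambda\ge0$, and let $\pi,\pi'$ be distributions on $\Omega_{p+1}$ with $\pi(A)+\pi'(B)\ge1-\lambda$ for every blocking pair. Then $\pi$ and $\pi'$ have a coupling in which the two types are incompatible with probability at most $\lambda$.
\end{lemma}

We now fix the constants. Put $N_k=8$, and for $p=k-1,\dots,1$ put
\[
r_p=2d_pN_{p+1}/\theta^2,\qquad N_p=10d_p^2r_p/\theta .
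\]
Next we define finite sets of \emph{labels}, in increasing order of $p$. Let $\Lambda_0$ have one element. A \emph{test} for stage $p$ is a function
\[
\varphi:\Lambda_{p-1}\times\Omega_p\times\cA_p\to\{0,1/r_p,2/r_p,\dots,1\}.
\]
An element of $\Lambda_p$ consists of an element of $\Lambda_{p-1}$ and one type in $\Omega_p$ for each pair $(\varphi,s)$, where $\varphi$ is a test and $1\le s\le r_p$. Let $K_p$ be $5d_p^2r_p$ times the number of tests for stage $p$, and let $K_k=2/\theta$. Finally, let $Q$ be a common multiple of the integers $r_p/\theta$ such that
\begin{equation}\label{eq:Q}
Q\ge 2d_p^2(1+K_{p+1})/\theta^2\qquad\text{for all }p<k .
\end{equation}
The only parameters that depend on $n$ are
\[
b_p=\bigl(Q\lceil n^{1/k}\rceil\bigr)^{k-p},\qquad 0\le p\le k .
\]

The subroutine below carries out stage $p<k$. It is given a graph $G_p$, a label $\ell_{p-1}(v)\in\Lambda_{p-1}$ for each vertex, and an integer $g$ that is a guess for $\mu(G)$. It tries every test, because the right one depends on updates that have not yet happened.

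\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textsc{sparsify}$(p,G_p,\ell_{p-1},g)$

\smallskip
Start with $H_p=\emptyset$. For each test $\varphi$, set $z_v(A)=0$ for all $v\in V$ and $A\in\cA_p$, and perform the following \emph{round} for $s=1,\dots,r_p$.
\begin{enumerate}
\item For each edge $uv\in G_p$ and each blocking pair $(A,B)$: if $z_u(A)+z_v(B)<1$, then add $1/b_p$ to both numbers and put $uv$ into $H_p$. Call this a \emph{raise}. If the round makes more than $5d_p^2\,g\,b_p$ raises, \emph{abort}.
\item For each $v$, let $a_{\varphi,s}(v)\in\Omega_p$ be the vector $z_v$ with its entries rounded down to multiples of $\theta$.
\item For each $v$ and $A$ with $a_{\varphi,s}(v)(A)>0$, subtract $\theta\,\varphi\bigl(\ell_{p-1}(v),a_{\varphi,s}(v),A\bigr)$ from $z_v(A)$.
\end{enumerate}
Return $H_p$ and the labels $\ell_p(v)=\bigl(\ell_{p-1}(v),(a_{\varphi,s}(v))_{\varphi,s}\bigr)$.
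}}
\medskip

Since $r_p/\theta$ divides $b_p$, every $z_v(A)$ is always a multiple of $1/b_p$ in $[0,1]$. A vertex that is isolated in $G_p$ gets only null types, so it need not be touched. The subroutine therefore takes $O(|G_p|+1)$ time.

\begin{lemma}\label{lem:basic}
Suppose that \textsc{sparsify} does not abort. Then $|H_p|\le K_p\,g\,b_p$, and every assignment $a_{\varphi,s}$ has the following properties.
\begin{enumerate}
\item At most $N_pg$ vertices have a non-null type.
\item The ends of every edge of $G_p\setminus H_p$ have compatible types.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on $|H_p|$ counts the raises. For one test, the raises add at most $10d_p^2r_pg$ to $\sum_{v,A}z_v(A)$. A vertex with a non-null type contributes at least $\theta$ to this sum, which proves the first property.

An edge $uv\notin H_p$ satisfies $z_u(A)+z_v(B)\ge1$ whenever it is examined. Nothing decreases before step 2, and rounding loses less than $2\theta$. This proves the second property.
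\end{proof}

\subsection{Handling edge updates}

Each insertion creates a new edge record, which is flagged when the edge is deleted. An edge that is inserted again counts as a new edge. We keep a list of the current edges and a log of the updates.

For each $g\in\{1,2,4,\dots\}$ with $g\le n$ we run a separate copy of the following scheme. Stage $p<k$ is rebuilt whenever the number of updates so far is a multiple of
\[
\Delta_p=g\,b_p/Q .
\]
Since $\Delta_{p+1}$ divides $\Delta_p$, a rebuild of one stage is followed at once by rebuilds of the later stages. To rebuild stage $p$, we form its input $G_p$ and call \textsc{sparsify}. The inputs are as follows.
\begin{itemize}
\item $G_1$ is the current graph. If it has more than $5g\,b_0$ edges, stage $1$ aborts without reading it.
\item $G_{p+1}$ consists of those current edges that are in $H_p$ or were inserted after the last rebuild of stage $p$. If stage $p$ aborted, then stage $p+1$ aborts too.
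\end{itemize}
The second rule also defines the graph $G_k$, which is formed only when it is needed.

The algorithm holds a matching $M$, and removes an edge from $M$ when that edge is deleted from the graph. From time to time it \emph{refreshes} $M$. Let $m_0$ be the size of $M$ just after the last refresh, with $m_0=0$ at the start. The next refresh comes after $\max(1,\lfloor\theta m_0\rfloor)$ updates, once any rebuilds that are due have been made.

A refresh considers every copy with $g\le4m_0+1$ in which no stage is currently aborted. It forms the graph $G_k$ of that copy and finds a matching of size at least $(1-\theta)\mu(G_k)$ in it. The largest of these matchings becomes $M$.

\subsection{Analysis of the algorithm}

\subsubsection{The update time}

The input of stage $p$ has $O(g\,b_{p-1})$ edges and can be formed in that much time. Stage $p$ is rebuilt once in $g\,b_p/Q$ updates. It therefore costs $O(n^{1/k})$ per update, and there are $O(\log n)$ copies.

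A refresh costs $\sum_{g\le4m_0+1}O(g\,b_{k-1})=O((m_0+1)n^{1/k})$, and it follows $\Omega(m_0+1)$ updates. Finding the record of a deleted edge takes $O(\log n)$ time. The amortized update time is thus $O(n^{1/k}\log n)$. Each stage of each copy stores its types in an array indexed by the vertices, so initialization takes $O(n\log n)$ time.

\subsubsection{The size of the matching}

Fix a moment at which a refresh takes place, and write $\mu=\mu(G)$. We may assume $\mu\ge1$. Consider the copy with $g\le\mu<2g$. For $p<k$, the symbols $G_p$, $H_p$ and $\ell_p$ refer to the latest rebuild of stage $p$ in this copy.

\begin{lemma}\label{lem:noabort}
No stage of this copy is currently aborted.
\end{lemma}

\begin{proof}
The current graph has a vertex cover $W$ with $|W|=2\mu<4g$. Fewer than $\Delta_p\le g\,b_p$ updates have occurred since stage $p$ was rebuilt, so $W$ meets all but $g\,b_p$ edges of $G_p$. In particular $|G_1|\le4gn+g\,b_1\le5g\,b_0$.

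In one round, each of the at most $4g\,d_p$ numbers $z_w(A)$ with $w\in W$ is raised at most $b_p$ times. Each edge that misses $W$ causes at most $d_p^2$ raises. The round thus makes at most $5d_p^2\,g\,b_p$ raises.
\end{proof}

The key property of \textsc{sparsify} is that, whatever the next stage does, some mixture of the assignments $a_{\varphi,s}$ forecasts it correctly.

\begin{lemma}\label{lem:calib}
Let $p<k$, and let $a':V\to\Omega_{p+1}$ be a random assignment. Suppose that every outcome of $a'$ has at most $N_{p+1}g$ non-null types. Suppose also that there is a fixed set of at most $\theta^2g\,b_p/(2d_p^2)$ \emph{bad} edges such that, in every outcome, the ends of all other edges of $H_p$ have compatible types.

Put $y_v(A)=\PP[a'(v)\in A]$. Then the pair $(\varphi,s)$ can be chosen at random so that $a=a_{\varphi,s}$ satisfies
\[
\sum_{h\in\Lambda_{p-1}}\ \sum_{t\in\Omega_p}\ \sum_{A\in\cA_p}
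\Biggl(\EX\sum_{v:\ \ell_{p-1}(v)=h,\ a(v)=t}\bigl(t(A)-\theta-y_v(A)\bigr)\Biggr)^{+}\le\theta g .
\]
\end{lemma}

We prove this lemma in Section~\ref{sec:calib}. First we use it to build a mirror system.

\begin{lemma}\label{lem:ratio}
$\mu(G_k)\ge(1-7k^2\sqrt\theta)\,\alpha_k\,\mu$.
\end{lemma}

\begin{proof}
Let $M^*$ be a maximum matching of the current graph. An edge $e\in M^*$ belongs to $G_p$ for the first $p$ such that $G_p$ was formed after $e$ was inserted. If $e\in H_p$, then also $e\in G_{p+1}$. So we can choose a stage $\tau(e)$ such that either $\tau(e)<k$ and $e\in G_{\tau(e)}\setminus H_{\tau(e)}$, or $\tau(e)=k$ and $e\in G_k$.

\emph{Choosing the types.} Apply Lemma~\ref{lem:cover} to $G_k$ and $M^*\cap G_k$, and let $a_k=c$. At most $2(1+\theta)\mu\le N_kg$ vertices have a non-null type under $a_k$. At most $2g/\theta=K_k\,g\,b_k$ edges of $G_k$ have incompatible ends.

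For $p=k-1,\dots,1$, obtain a random assignment $a_p$ from Lemma~\ref{lem:calib} with $a'=a_{p+1}$. The bad edges are those of $H_p\setminus G_{p+1}$, together with $H_{p+1}$ if $p+1<k$, or with the edges that $c$ fails to cover if $p+1=k$. Their number is at most
\[
\Delta_p+K_{p+1}\,g\,b_{p+1}\le(1+K_{p+1})\,g\,b_p/Q .
\]
So Lemma~\ref{lem:basic} and \eqref{eq:Q} show that the hypotheses hold. We make the random choices for different $p$ independently. In every outcome, the ends of each $e\in M^*$ have compatible types at stage $\tau(e)$.

\emph{The system.} Let $\Xi$ consist of the pairs $(v,\omega)$, where $v\in V$ and $\omega$ is a joint outcome of positive probability. Give $(v,\omega)$ the weight $\PP[\omega]/\mu$. Let $\cF_p$ partition $\Xi$ according to $(a_1(v),\dots,a_p(v))$, and put $X_p=\EX[c\mid\cF_p]$. Then
\[
\int_\Xi X_k\le(1+\theta)\,\mu(G_k)/\mu .
\]
For each $e=uv\in M^*$ and each $\omega$, mark $(u,\omega)$ and $(v,\omega)$, make them partners, and give them the time $\tau(e)$. The marked points have weight $2$.

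Let $P$ be a cell of $\cF_p$ with $p<k$, and let $t$ be the value of $a_p$ on $P$. Let $\pi_P$ be the distribution of $a_{p+1}$ on $P$, and put
\[
\err(P)=\max_{A\in\cA_p}\bigl(t(A)-\theta-\pi_P(A)\bigr)^+ .
\]
The types $a_1(v),\dots,a_{p-1}(v)$ are determined by the label $\ell_{p-1}(v)$ and by random choices that are independent of $a_p$ and $a_{p+1}$. Hence $\mu\,m(P)\,(t(A)-\theta-\pi_P(A))$ is a combination, over the labels $h$, of the expectations in Lemma~\ref{lem:calib}. The coefficient of $h$ is the probability that a vertex with label $h$ receives the first $p-1$ types of $P$. For fixed $h$ and $t$, these coefficients add up to at most $1$ over all cells. Therefore
\begin{equation}\label{eq:err}
\sum_{P\in\cF_p}m(P)\,\err(P)\le\theta g/\mu\le\theta .
\end{equation}

\emph{The coupling.} Take two partners with time $p$, and let $P_p,P'_p$ be their cells in $\cF_p$. We choose cells $P_j,P'_j\in\cF_j$ for $j=p+1,\dots,k$ in turn. Suppose that the stage-$j$ types of $P_j$ and $P'_j$ are compatible. Then every blocking pair satisfies
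\[
\pi_{P_j}(A)+\pi_{P'_j}(B)\ge1-4\theta-\err(P_j)-\err(P'_j),
\]
and we draw the two next types from the coupling of Lemma~\ref{lem:couple}. If the types are not compatible, we draw the next ones independently. At the end we draw $\zeta$ from $P_k$ and $\zeta'$ from $P'_k$.

Given the past of both sides, each side moves with its correct conditional distribution. So $\zeta$ and $\zeta'$ have the right marginals, and $S_j=X_j(\zeta)+X_j(\zeta')$ is a martingale. If the types remain compatible to the end, then $S_k\ge1$. Thus
\[
\EX(1-S_k)^+\le\lambda:=\sum_{j=p}^{k-1}\bigl(4\theta+\EX\,\err(P_j)+\EX\,\err(P'_j)\bigr),
\]
and in particular $S_p\ge1-\lambda$.

Regard $\lambda$ as a function on the marked points. Applying \eqref{eq:err} once for each pair $(p,j)$ and each side shows that $\int\lambda\le8k\theta+2k^2\theta\le10k^2\theta$. Unmark all pairs with $\lambda>\sqrt\theta$. They have weight at most $10k^2\sqrt\theta$. Rescale the weights so that the marked points again have weight $2$, and divide the martingale by $1-\sqrt\theta$.

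Now every marked pair has $S_p\ge1$ and $\EX(1-S_k)^+\le\sqrt\theta$. Hence
\[
\EX|S_k-1|\le S_p-1+2\sqrt\theta\le S_p-1+1/k ,
\]
and Doob's inequality gives (M2). We have obtained a mirror system, so
\[
\alpha_k\le\frac{(1+\theta)\,\mu(G_k)/\mu}{(1-\sqrt\theta)(1-5k^2\sqrt\theta)} .
\]
This implies the lemma.
\end{proof}

We claim that every refresh considers the copy with $g\le\mu<2g$. If it does, then it finds a matching of size at least $(1-\theta)(1-7k^2\sqrt\theta)\alpha_k\mu\ge\mu/3$. At the next refresh we then have $\mu(G)\le3m_0+\max(1,\theta m_0)\le4m_0+1$. The claim follows by induction.

Between refreshes, $|M|$ falls by a factor of at most $1-\theta$, and $\mu(G)$ grows by a factor of at most $1+\theta$. So at all times $|M|\ge(1-10k^2\sqrt\theta)\,\alpha_k\,\mu(G)$. This proves the following theorem.

\begin{theorem}\label{thm:alg}
For every $k\ge2$ and $\eta>0$, a matching of size at least $(\alpha_k-\eta)\mu(G)$ can be maintained deterministically in amortized $O_{k,\eta}(n^{1/k}\log n)$ time per update, after $O_{k,\eta}(n\log n)$ initialization time.
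\end{theorem}

\subsection{Proof of Lemma~\ref{lem:calib}}\label{sec:calib}

Write $r,b,d$ for $r_p,b_p,d_p$, and let $f$ be the number of bad edges. No set in $\cA_p$ contains the null type, so
\[
Y:=\sum_{v,A}y_v(A)\le d\,N_{p+1}\,g=\theta^2rg/2 .
\]
Triples $(h,t,A)$ with $t(A)=0$ contribute nothing to the sum in the lemma. Define a vector $e_{\varphi,s}$, indexed by the other triples, by
\[
e_{\varphi,s}(h,t,A)=\sum_{v:\ \ell_{p-1}(v)=h,\ a_{\varphi,s}(v)=t}\bigl(t(A)-\theta-y_v(A)\bigr).
\]
The sum in the lemma is the maximum of $\langle\psi,\EX\,e_{\varphi,s}\rangle$ over all vectors $\psi$ with entries in $[0,1]$. By the minimax theorem, it suffices to find for each such $\psi$ a pair $(\varphi,s)$ with $\langle\psi,e_{\varphi,s}\rangle\le\theta g$.

Let $\varphi$ be the test obtained by rounding the entries of $\psi$ up to multiples of $1/r$, with value $0$ on the remaining triples. Since $t(A)-\theta\ge0$ in every coordinate,
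\[
\langle\psi,e_{\varphi,s}\rangle\le\langle\varphi,e_{\varphi,s}\rangle+Y/r .
\]
We follow the potential $\Pi=\sum_{v,A}(z_v(A)-y_v(A))^2$ through the rounds for $\varphi$. It starts at no more than $Y$.

A raise for the edge $uv$ and the pair $(A,B)$ happens only when $z_u(A)+z_v(B)\le1-1/b$. It changes $\Pi$ by
\[
\frac2b\bigl(z_u(A)+z_v(B)-y_u(A)-y_v(B)\bigr)+\frac2{b^2}\ \le\ \frac2b\bigl(1-y_u(A)-y_v(B)\bigr).
\]
The edge $uv$ lies in $H_p$. If it is not bad, then in every outcome $a'(u)\in A$ or $a'(v)\in B$. Then $y_u(A)+y_v(B)\ge1$, and $\Pi$ does not increase. Bad edges cause at most $rd^2f$ raises in all, and each of these adds at most $2/b$.

In step 3, consider a coordinate with value $z\ge t(A)>0$, target $y$ and test value $\phi\in[0,1]$. Its term in $\Pi$ changes by
\[
-2\theta\phi(z-y)+\theta^2\phi^2\le-2\theta\phi\,(t(A)-\theta-y).
\]
So step 3 of round $s$ changes $\Pi$ by at most $-2\theta\langle\varphi,e_{\varphi,s}\rangle$. Since $\Pi$ is never negative,
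\[
2\theta\sum_{s=1}^r\langle\varphi,e_{\varphi,s}\rangle\le Y+2rd^2f/b .
\]
For the best $s$ we obtain
\[
\langle\psi,e_{\varphi,s}\rangle\le\frac Yr+\frac Y{2\theta r}+\frac{d^2f}{\theta b}\le\frac{Y}{\theta r}+\frac{d^2f}{\theta b}\le\theta g .
\]
This proves the lemma.\hfill$\Box$

\section{The cost of a mirror system}\label{sec:cost}

Throughout this section we consider a $k$-step mirror system of cost
\[
C\le\tfrac12+\sigma,\qquad\text{where }\sigma=x^2
\]
and $x>0$ is sufficiently small. Our aim is to show that $k$ is large. The constants in $O(\cdot)$ and $\Omega(\cdot)$ are now absolute.

A \emph{level} is a real number $y$ with $|y-\frac12|\le10x$. Let $T_y$ be the first time $t$ with $X_t\ge y$, or $\infty$ if there is none, and let $R_y=\{T_y<\infty\}$. For a marked point put $Z=X_\tau$, and let $Z'$ be the value of $Z$ at its partner. Thus $Z+Z'\ge1$. The \emph{band} $B(y,\delta)$ is the set of marked points outside $R_{y+\delta}$ that have $Z\ge y$.

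\subsection{Consequences of a small cost}

\begin{lemma}\label{lem:tight}
For every level $y$, the following hold.
\begin{enumerate}
\item[(a)] $m(R_y)=C/y-O(\sigma)=1+O(x)$.
\item[(b)] $\int_{R_y}(X_{T_y}-y)+\int_{\Xi\setminus R_y}X_k=O(\sigma)$.
\item[(c)] Except for weight $O(\sigma)$, the points of $R_y$ are marked and have $Z\ge y$.
\item[(d)] The marked points with $Z\ge y$ and $Z'>1-y$ have weight $O(\sigma)$.
\item[(e)] Let $|y-\frac12|\le5x$ and $\sigma\le\delta\le x$. Then $m(B(y,\delta))=O(\delta)$. If $1-y$ is not a value of the martingale, then $\iota$ maps $B(y,\delta)$ into $B(1-y-\delta,\delta)$, except for weight $O(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By optional stopping, the left side of (b) equals $C-y\,m(R_y)$. Hence $m(R_y)\le C/y$. Every marked point has $Z\ge y$ or $Z'>1-y$, and $\iota$ preserves weight. So
\begin{align*}
2+m\{Z\ge y,\ Z'>1-y\}&=m\{Z\ge y\}+m\{Z>1-y\}\\
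&\le m(R_y)+m(R_{1-y})\ \le\ \frac{C}{y(1-y)}\ \le\ 2+O(\sigma).
\end{align*}
Each inequality used here is therefore tight to within $O(\sigma)$. This gives (a)--(d).

The first part of (e) follows from (a). A point of $B(y,\delta)$ has $Z<y+\delta$, so $Z'>1-y-\delta$. By (d), it has $Z'<1-y$ except for weight $O(\sigma)$. By (c) at the level $1-y$, its partner then lies outside $R_{1-y}$, again except for weight $O(\sigma)$.
\end{proof}

The next lemma is the gambler's ruin estimate, with overshoots controlled by Lemma~\ref{lem:tight}(b).

\begin{lemma}\label{lem:ruin}
Let $y<y'$ be levels.
\begin{enumerate}
\item[(a)] Let $S$ be a stopping time, and suppose that $S\le T_{y'}$ and $X_S\ge y$ on $E=\{S<\infty\}$. Then
\[
m(E\setminus R_{y'})\le\frac{y'-y}{y}\,m(E\cap R_{y'})+O(\sigma).
\]
\item[(b)] Let $0<D\le x$. Say that a point of $R_y$ \emph{climbs to $y'$ within $D$} if $T_{y'}<\infty$ and $X_t\ge y-D$ for $T_y\le t\le T_{y'}$. The points of $R_y$ that fail to do so have weight $O((y'-y+\sigma)/D)$.
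\end{enumerate}
\end{lemma}

\begin{proof}
For (a), optional stopping and Lemma~\ref{lem:tight}(b) give
\[
y\,m(E)\le\int_EX_S=\int_EX_{\min(T_{y'},k)}\le y'\,m(E\cap R_{y'})+O(\sigma).
\]
For (b), let $E$ be the set of failing points. Starting at $T_y$, stop when the martingale falls below $y-D$, when it reaches $y'$, or at time $k$. In the same way we get
\[
y\,m(R_y)\le(y-D)\,m(E)+y'\,m(R_y\setminus E)+O(\sigma).
\]
Rearranging proves both claims.
\end{proof}

\subsection{A first bound}

Fix a level $a\in[\frac12+3x,\frac12+4x]$ such that $1-a$ is not a value of the martingale. Define the \emph{crossing time}
\[
\Theta=\int_{R_a}(T_a-T_{1-a}).
\]
Partners have the same time $\tau$. So the martingale cannot, on average, pass $a$ much later than it passes $1-a$.

\begin{lemma}\label{lem:fast}
$\Theta=O(kx)$.
\end{lemma}

\begin{proof}
Fix a time $t$. Put $\nu(y)=m\{t<T_y<\infty\}$ and $b=a+x$. Let $E=\{t<T_a<\infty\}$ and $U=E\setminus R_b$. By optional stopping,
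\[
b\,m(E\cap R_b)\le\int_EX_{T_a}\le a\,\nu(a)+O(\sigma).
\]
Therefore $m(U)\ge(x/b)\,\nu(a)-O(\sigma)$.

By Lemma~\ref{lem:tight}(c) and (e), except for weight $O(\sigma)$, a point of $U$ lies in $B(a,x)$ and its partner lies in $B(1-b,x)$. Their common time satisfies $\tau\ge T_a>t$.

Let $S$ be the first time $s$ with $t<s<T_{1-a}$ and $X_s\ge1-b$. Each of these partners has $S<\infty$ and lies outside $R_{1-a}$. Every point of $R_{1-a}$ with $S<\infty$ is counted in $\nu(1-a)$. So Lemma~\ref{lem:ruin}(a) gives
\[
m(U)\le\frac{x}{1-b}\,\nu(1-a)+O(\sigma).
\]
Comparing the two bounds on $m(U)$, we get $\nu(a)\le\nu(1-a)+O(x)$. Consequently
\[
m\{T_{1-a}\le t<T_a<\infty\}\le\nu(a)-\nu(1-a)+m(R_{1-a}\setminus R_a)=O(x).
\]
Summing over $t$ proves the lemma.
\end{proof}

This already yields a gain of order $1/k$. Place $\Omega(1/x)$ levels between $1-a$ and $a$, spaced by a large constant multiple of $\sigma$. By Lemma~\ref{lem:tight}(b), two consecutive levels are passed at the same time only on a set of weight at most $\frac14$. Since $m(R_a)\ge\frac12$, we get $\Theta=\Omega(1/x)$. Hence $k=\Omega(1/x^2)$, that is, $\alpha_k\ge\frac12+\Omega(1/k)$.

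\subsection{On improving the gain beyond $1/k$}

We have not yet used (M2). We now use it to show that $\Theta\ge x^{-2+o(1)}$. From here on, assume that $\sigma\ge1/k$.

The idea is as follows. Start at the moment when the martingale first passes a level. Compare the time that it later spends in a short interval just above this level with the time that it spends in a short interval just below. By (M2), the two have almost the same distribution. On the other hand, once the martingale has climbed through the upper interval, that interval is itself just below a new record. So the time spent above is one fresh crossing plus a copy of the time spent below. Repeating this shows that the interval is crossed many times.

Property (M2) concerns the time $\tau$, which is not a stopping time. Our first step is to show that the future looks the same from $\tau$ as from a first passage.

\begin{lemma}\label{lem:sample}
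Let $|y-\frac12|\le5x$ and $\sigma\le\delta\le x$, and put $\kappa=(\sigma/\delta)^{1/4}$. For $F:\Xi\to[0,1]$ let $Y_t=\EX[F\mid\cF_t]$. Then
\[
\int_{B(y,\delta)}Y_\tau=2\delta\Bigl(\int_{R_y}F+O(\kappa)\Bigr).
\]
\end{lemma}

\begin{proof}
Let $J=\lceil\kappa^{-3}\rceil$, so that $J\sigma=O(\kappa\delta)$. Put $y_i=y+i\delta/J$ and $L_i=R_{y_i}\setminus R_{y_{i+1}}$ for $0\le i<J$. Let $B_i$ be the set of marked points of $L_i$ with $Z\ge y_i$. Then $\bigcup_iB_i\subseteq B(y,\delta)\subseteq\bigcup_iL_i$. By Lemma~\ref{lem:tight}(c), these three sets differ by weight $O(J\sigma)$.

On $R_{y_i}$ put $W_i=Y_{T_{y_i}}$. Let $S_i$ be the first time $t$ with
\[
T_{y_i}\le t<T_{y_{i+1}},\qquad X_t\ge y_i,\qquad|Y_t-W_i|>\kappa .
\]
The increments of $Y$ over the time intervals belonging to different $i$ are orthogonal, and $0\le Y\le1$. Hence $\sum_im\{S_i<\infty\}\le\kappa^{-2}m(R_y)$.

A point of $B_i$ with $|Y_\tau-W_i|>\kappa$ has $S_i<\infty$ and lies outside $R_{y_{i+1}}$. By Lemma~\ref{lem:ruin}(a), the total weight of such points, over all $i$, is $O(\kappa^{-2}\delta/J+J\sigma)=O(\kappa\delta)$. As $m(B(y,\delta))=O(\delta)$, it follows that
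\[
\int_{B(y,\delta)}Y_\tau=\sum_i\int_{L_i}W_i+O(\kappa\delta).
\]

The value of $W_i$ is known at time $T_{y_i}$. So optional stopping and Lemma~\ref{lem:tight}(b) give
\[
y_i\int_{R_{y_i}}W_i=y_{i+1}\int_{R_{y_{i+1}}}W_i+O(\sigma).
\]
Therefore
\[
\int_{L_i}W_i=\frac{\delta}{Jy_{i+1}}\int_{R_{y_i}}W_i+O(\sigma)=\frac{2\delta}{J}\Bigl(\int_{R_y}F+O(x)\Bigr)+O(\sigma).
\]
Here we used $\int_{R_{y_i}}W_i=\int_{R_{y_i}}F$ and $m(R_y\setminus R_{y_i})=O(x)$. To finish, sum over $i$ and note that $x\le\sigma/\delta\le\kappa$.
\end{proof}

For a level $y$, an interval $I$ and a radius $D$, define a function on $R_y$ by
\[
\Occ(y,I,D)=\#\bigl\{s\ge T_y:\ X_s-y\in I,\ \text{ and }\ |X_t-y|\le D\ \text{ for all }T_y\le t\le s\bigr\}.
\]
This is the time spent in $y+I$ between the first passage of $y$ and the exit from $[y-D,y+D]$. We truncate it at $q$ and average it over $y$:
\[
\Phi(I,D,q)=\frac1{2x}\int_{1/2-x}^{1/2+x}\Bigl(\int_{R_y}\min\bigl(\Occ(y,I,D),q\bigr)\Bigr)\,dy .
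\]
Translating the range of $y$ by $h$, where $|h|\le x$, changes this average by $O(q|h|/x)$.

\begin{lemma}[Reflection]\label{lem:reflect}
Let $\sigma\le\delta\le\rho\le D\le x$, $w\ge\delta$ and $q\ge0$. Put $\kappa=(\sigma/\delta)^{1/4}$. Then
\[
\Phi\bigl([-w-\rho,\rho],\,D+2\rho,\,q\bigr)\ \ge\ \Phi\bigl([\delta,w],D,q\bigr)-q\cdot O(\kappa+\delta/\rho).
\]
\end{lemma}

\begin{proof}
We may assume $q>0$. Fix $y\in[\frac12-x,\frac12+x]$ such that $1-y$ is not a value of the martingale. This excludes only finitely many $y$. Put $y'=1-y-\delta$.

Define $F$ on $R_y$ and $F'$ on $R_{y'}$ by
\[
F=\tfrac1q\min\bigl(\Occ(y,[\delta,w],D),q\bigr),\qquad
F'=\tfrac1q\min\bigl(\Occ(y',[-w-\rho,\rho],D+2\rho),q\bigr),
\]
and let both vanish elsewhere. Then change $F'$ to $1$ at the points of $R_{y'}$ that do not climb to $y'+\delta$ within $D$. By Lemma~\ref{lem:ruin}(b), this changes $\int F'$ by $O(\delta/D)$. Let $Y$ and $Y'$ be the martingales of conditional expectations of $F$ and $F'$.

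Take $\xi\in B(y,\delta)$ whose partner is in $B(y',\delta)$. Let $p$ be their time and $P,P'$ their cells. On $P$ we have $T_y\le p<T_{y+\delta}$, and on $P'$ we have $T_{y'}\le p<T_{y'+\delta}$. In particular $X_p(P)+X_p(P')-1<\delta$. Since $1/k\le\delta$, the coupling in (M2) satisfies, with probability at least $1-2\delta/\rho$,
\begin{equation}\label{eq:mirror}
\bigl|(X_t(\zeta')-y')+(X_t(\zeta)-y)-\delta\bigr|\le\rho\qquad\text{for all }t\ge p .
\end{equation}

We claim that \eqref{eq:mirror} implies $F'(\zeta')\ge F(\zeta)$. We may assume that $F'$ was not changed at $\zeta'$. Then the path of $\zeta'$ stays in $[y'-D,y'+\delta)$ from time $T_{y'}$ to time $p$. Let $s$ be a time counted in $F(\zeta)$. Since $X_s(\zeta)\ge y+\delta$, we have $s>p$. By \eqref{eq:mirror}, the path of $\zeta'$ stays within $D+2\rho$ of $y'$ from $p$ to $s$, and $X_s(\zeta')-y'\in[-w-\rho,\rho]$. So $s$ is also counted in $F'(\zeta')$, which proves the claim.

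It follows that $Y'_\tau(\iota\xi)\ge Y_\tau(\xi)-2\delta/\rho$. By Lemma~\ref{lem:tight}(e),
\[
\int_{B(y',\delta)}Y'_\tau\ge\int_{B(y,\delta)}Y_\tau-O(\sigma+\delta^2/\rho).
\]
Lemma~\ref{lem:sample} now gives $\int_{R_{y'}}F'\ge\int_{R_y}F-O(\kappa+\delta/\rho)$. Undo the change to $F'$ and average over $y$. The range of $y'$ is that of $y$ translated by $-\delta$. The errors $O(\delta/D)$ and $O(\delta/x)$ are both $O(\delta/\rho)$.
\end{proof}

Put
\[
e(d,q)=\Phi([-d,d],d,q)/q .
\]
If $e(d,q)$ is close to $1$, then after a typical first passage the martingale needs about $q$ steps or more to move a distance $d$. The next lemma says that multiplying the distance by a little more than $A$ multiplies this time by $A^2$.

\begin{lemma}[Amplification]\label{lem:amp}
Let $A\ge2$ be an integer, and let $\Gamma\ge40$, $q>0$ and $d\ge A^{11}\sigma$. Suppose that $d':=\Gamma Ad\le x$. Then
\[
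e(d',A^2q)\ge e(d,q)-O(1/A+1/\Gamma).
\]
\end{lemma}

\begin{proof}
Put $\rho=d/A$ and $\delta=d/A^3$. Then $(\sigma/\delta)^{1/4}\le A^{-2}$ and $\delta/\rho=A^{-2}$. For $0\le j\le A$ put
\[
w_j=4d+3j\rho,\qquad I_j=[\delta,w_j],\qquad D_j=d'/2+11jd,\qquad u_j=\Phi(I_j,D_j,jq).
\]
Note that $u_0=0$, that $w_j\le7d$, and that $D_j+8Ad\le d'$.

\emph{One interval is crossed $A$ times.} Fix $j<A$, and put $I^-=[-w_j-\rho,\rho]$. By Lemma~\ref{lem:reflect},
\begin{equation}\label{eq:below}
\Phi(I^-,D_j+2\rho,jq)\ge u_j-O(q/A).
\end{equation}
Let $h=w_j+\rho+\delta$, so that $4d\le h\le9d$. Consider a point of $R_y$ that climbs to $y+h$ within $d'/2$. By Lemma~\ref{lem:ruin}(b), this excludes weight $O(1/(\Gamma A))$. At such a point,
\[
\Occ(y,I_{j+1},D_{j+1})\ \ge\ \Occ(y+2d,[-d,d],d)+\Occ(y+h,I^-,D_j+2\rho).
\]
To see this, observe that from $T_y$ until just before $T_{y+h}$ the path stays within $D_{j+1}$ of $y$. The times counted by the first term on the right come before $T_{y+h}$, and at these times $X-y\in[d,3d]\subseteq I_{j+1}$. The times counted by the second term are at least $T_{y+h}$. They are counted on the left as well, because $h+I^-\subseteq I_{j+1}$ and $h+D_j+2\rho\le D_{j+1}$.

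We now use the inequality $\min(s+s',(j+1)q)\ge\min(s,q)+\min(s',jq)$, integrate over these points, and average over $y$. The excluded points cost $Aq\cdot O(1/(\Gamma A))$. The translations by $2d$ and $h$ cost $Aq\cdot O(d/x)$, which is no larger. With \eqref{eq:below} this gives
\[
u_{j+1}\ge u_j+q\bigl(e(d,q)-O(1/A+1/\Gamma)\bigr).
\]
Hence $u_A\ge Aq\,\bigl(e(d,q)-O(1/A+1/\Gamma)\bigr)$.

\emph{There are $A$ disjoint intervals.} The intervals $8id+I_A$ for $0\le i<A$ are pairwise disjoint. Consider a point of $R_y$ that climbs to $y+8Ad$ within $d'/2$. This excludes weight $O(1/\Gamma)$. Since $D_A+8Ad\le d'$, at such a point we have
\[
\Occ(y,[-d',d'],d')\ge\sum_{i=0}^{A-1}\Occ(y+8id,I_A,D_A).
\]
Truncate each term on the right at $Aq$ and the left side at $A^2q$, and average as before. Each translation has length at most $8Ad\le8x/\Gamma$. We obtain
\[
A^2q\,e(d',A^2q)\ge A\,u_A-A^2q\cdot O(1/\Gamma),
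\]
and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:cost}
For every $\gamma>0$ and all sufficiently large $k$, we have $\alpha_k\ge\frac12+k^{-2/3-\gamma}$.
\end{theorem}

\begin{proof}
We may assume $\gamma\le\frac13$. Put $x=k^{-1/3-\gamma/2}$, so that $\sigma=k^{-2/3-\gamma}\ge1/k$. Suppose that some $k$-step mirror system has cost at most $\frac12+\sigma$. Fix an integer $L$, depending only on $\gamma$, such that
\begin{equation}\label{eq:L}
\Bigl(\frac13+\frac\gamma2\Bigr)\Bigl(1+\frac{2L}{L+12}\Bigr)>1 .
\end{equation}
Put
\[
A=\lfloor x^{-1/(L+12)}\rfloor,\qquad\Gamma=A^{1/L},\qquad d_i=A^{11}\sigma\,(\Gamma A)^i\quad(0\le i\le L).
\]
Then $d_L=A^{L+12}\sigma\le x$. Both $A$ and $\Gamma$ tend to infinity with $k$.

We have $\Occ(y,[-d_0,d_0],d_0)\ge1$ unless $X_{T_y}-y>d_0$. So Lemma~\ref{lem:tight}(a) and (b) give $e(d_0,1)\ge1-O(x+A^{-11})$. Applying Lemma~\ref{lem:amp} $L$ times, we find that $e(d_L,A^{2L})\ge\frac34$ when $k$ is large. Hence some $y\in[\frac12-x,\frac12+x]$ satisfies
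\[
\int_{R_y}\min\bigl(\Occ(y,[-d_L,d_L],d_L),\,A^{2L}\bigr)\ge\tfrac34A^{2L}.
\]
We have $1-a<y$ and $y+d_L<a$. So on $R_a$, every time counted here lies in $[T_{1-a},T_a)$. Since $m(R_y\setminus R_a)=O(x)$, it follows that $\Theta\ge\frac12A^{2L}$.

Lemma~\ref{lem:fast} now gives $k=\Omega(A^{2L}/x)$. Up to a factor depending on $L$, the right side is $x^{-1-2L/(L+12)}$. By \eqref{eq:L}, this is impossible for large $k$.
\end{proof}

Theorem~\ref{thm:main} follows. Apply Theorem~\ref{thm:cost} with $\gamma/2$, and then apply Theorem~\ref{thm:alg} with $\eta=k^{-2/3-\gamma/2}-k^{-2/3-\gamma}$.

\section{Postscript}

We have shown that factor $2-\eps$ for an explicit matching costs only $n^{\eps^{3/2-o(1)}}$ amortized time per update, without randomization. The algorithm does not need to know $\alpha_k$. Any better lower bound on $\alpha_k$, including one for a small value of $k$, improves its guarantee through Theorem~\ref{thm:alg}. We have not determined these numbers, and we have not proved that the exponent $2/3$ in Theorem~\ref{thm:cost} is best possible.

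The large constants come from trying every test and from forecasting every function of the future. Section~\ref{sec:cost} uses only a few such functions. It would be interesting to find a version of \textsc{sparsify} whose cost is polynomial in $k$, since $k$ could then grow with $n$.

The main question remains whether one fixed factor below $2$ can be maintained in subpolynomial time. The streaming lower bound of \cite{AJX2} suggests that one pass of successive sparsification will not be enough for this. It does not rule out other dynamic algorithms.

\section{Appendix}

\subsubsection*{Proof of Lemma~\ref{lem:cover}}

By the Tutte--Berge formula there is a set $U\subseteq V$ with
\[
\mu(H)=|U|+\sum_S\lfloor|S|/2\rfloor,
\]
where $S$ ranges over the components of $H-U$. Put $c=1$ on $U$. If $|S|>1/\theta$, put $c=\frac12$ on all of $S$. This costs $|S|/2\le(1+\theta)\lfloor|S|/2\rfloor$. If $|S|\le1/\theta$, put $c=\frac12$ on the ends of the edges of $M^*$ inside $S$, and $c=0$ on the rest of $S$. This costs at most $\lfloor|S|/2\rfloor$.

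Every edge of $M^*$ is now covered. An uncovered edge lies inside a component with $|S|\le1/\theta$, and such a component has at most $\binom{|S|}2\le\lfloor|S|/2\rfloor/\theta$ edges. Summing over the components proves the lemma.\hfill$\Box$

\subsubsection*{Proof of Lemma~\ref{lem:couple}}

Consider the largest mass that can be transported from $\pi$ to $\pi'$ along compatible pairs. By the max-flow min-cut theorem, it equals the minimum of $\pi(A)+\pi'(B)$ over all $A,B\subseteq\Omega_{p+1}$ such that $t\sim t'$ implies $t\in A$ or $t'\in B$.

Take such a pair, and suppose that $0\in A$. If some $t'\notin B$ is compatible with $0$, then $t'$ is compatible with every type. In that case $A=\Omega_{p+1}$, and the sum is at least $1$. Otherwise we may remove $0$ from $A$. Treat $B$ in the same way.

So either the sum is at least $1$, or it is at least the sum for some blocking pair. In both cases it is at least $1-\lambda$. We therefore transport mass at least $1-\lambda$ along compatible pairs, and couple the remaining mass arbitrarily.\hfill$\Box$

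\end{document}
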